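\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\renewcommand{\S}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\ii}{{\rm i}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
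\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\sB}{\mathsf B}
\newcommand{\sO}{\mathsf O}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Reducibility up to the critical order]{Reducibility of the Schr\"odinger equation on spheres and Zoll manifolds up to the critical order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the linear Schr\"odinger equation on a sphere, or on a Zoll manifold, with a small time quasi-periodic perturbation of any order less than $1$ is reducible for most frequencies. This was known up to order $1/2$. The threshold $1$ is optimal: for each order between $1$ and $2$ we give a perturbation for which reducibility fails at every frequency. Under a parity condition we reach every order less than $3/2$. For time periodic perturbations we reach every order less than $2$, for almost every frequency and with no smallness assumption.
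\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a Zoll manifold of dimension $n$, that is, a compact Riemannian manifold whose geodesics are all closed with minimal period $2\pi$. The main example is the sphere $\S^n$. We study the equation
\begin{equation}\label{LS}\tag{LS}
\ii\pa_tu=-\Delta u+\eps W(\omega t)u,\qquad t\in\R,\quad x\in M,
\end{equation}
where $\omega\in\R^d$ and $W(\vphi)$, $\vphi\in\T^d=(\R/2\pi\Z)^d$, is a family of symmetric operators which does not depend on $\omega$. We write $\cA_m$ for the pseudo-differential operators with symbol in $S^m_{1,0}$, and we set $\cO_0=[1/2,3/2]^d$.

The spectrum of $-\Delta$ consists of clusters. Let $E_k$ be the spectral subspace of the $k$-th cluster (on $\S^n$, the spherical harmonics of degree $k$) and let $\Pi_k$ be the projector on $E_k$. The \emph{average} of an operator $B$ is $\av B=\sum_k\Pi_kB\Pi_k$, and $B$ is \emph{block-diagonal} if $B=\av B$. The Floquet operator of \eqref{LS} is
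\[
\cF=\cF_\omega=\omega\cdot D-\Delta+\eps W(\vphi),\qquad D=-\ii\pa_\vphi .
\]
A family $\Psi(\vphi)$ of unitary operators on $L^2(M)$ is called \emph{regular} if $\Psi(\vphi)^{\pm1}u$ is smooth on $\T^d\times M$ for each $u\in C^\infty(M)$ and
\begin{equation}\label{regular}
\sup_\vphi\|\pa_\vphi^\beta\Psi(\vphi)^{\pm1}\|_{\cL(H^{s+2|\beta|},H^s)}<\infty\qquad\forall\, s\in\R,\ \beta\in\N^d .
\end{equation}
We say that \eqref{LS} is \emph{reducible} if
\begin{equation}\label{red}
\Psi\,\cF\,\Psi^{-1}=\omega\cdot D-\Delta+Z
\end{equation}
with $\Psi$ regular and $Z$ symmetric, independent of $\vphi$, and bounded from $H^{s+m}$ to $H^s$ for some $m<2$ and all $s$. In this case $v=\Psi(\omega t)u$ turns \eqref{LS} into the autonomous equation $\ii\pa_tv=(-\Delta+Z)v$.

\begin{theorem}\label{thm:main}
Let $0\le\rho<1$ and assume
\begin{equation}\label{hyp}
W\in C^\infty(\T^d;\cA_{1+\rho/2}),\qquad \av W\in C^\infty(\T^d;\cA_\rho).
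\end{equation}
For each $\gamma\in(0,1)$ there are constants $\eta_0\in(0,1]$ and $C_s$, $s\in\R$, with the following property. If $0<\eta:=\eps/\gamma\le\eta_0$, there is a set $\cO_{\eps,\gamma}\subset\cO_0$ with
\[
{\rm meas}(\cO_0\setminus\cO_{\eps,\gamma})\le C(M,d)\,\gamma
\]
such that \eqref{LS} is reducible for all $\omega\in\cO_{\eps,\gamma}$. Moreover, for all $s\in\R$ and $\vphi\in\T^d$,
\begin{itemize}
\item $Z$ is block-diagonal and $\|Z\|_{\cL(H^{s+\rho},H^s)}\le C_s\eta$;
\item $\|\Psi(\vphi)^{\pm1}\|_{\cL(H^s)}\le1+C_s\eta$ and $\|\Psi(\vphi)^{\pm1}-\Id\|_{\cL(H^{s+\rho},H^s)}\le C_s\eta$.
\end{itemize}
If $M=\S^n$, $n\ge2$, then $\eta_0$ and $C_s$ do not depend on $\gamma$. One may then take $\gamma=\eps^a$ for any $a\in(0,1)$.
\end{theorem}

The theorem applies to \emph{every} perturbation of order less than $1$. On $\S^n$ it also applies to every perturbation of order less than $3/2$ which anticommutes with the antipodal map, since then $\av W=0$. Finally, we shall see that its conclusion holds on $\S^2$ for
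\begin{equation}\label{model}
W(\vphi)=\tfrac12\big(w(\vphi,x)(-\ii\pa_\phi)^\alpha+(-\ii\pa_\phi)^\alpha w(\vphi,x)\big)+v(\vphi,x),\qquad 0\le\alpha<\tfrac32 .
\end{equation}
Here $w,v$ are smooth, real and odd in $x$, $\phi$ is the longitude, and $(-\ii\pa_\phi)^\alpha$ multiplies $e^{\ii j\phi}$ by ${\rm sign}(j)|j|^\alpha$. This is the model of Feola and Gr\'ebert \cite{FG}, written in symmetric form; they assume $\alpha<1/2$. (Their sign in front of $\Delta$ is obtained by reversing time.)

Without a condition on $\av W$, the threshold $1$ cannot be raised.

\begin{theorem}\label{thm:sharp}
Let $M=\S^n$, $n\ge2$, $d\ge2$ and $1<\delta<2$. There is a symmetric $W\in C^\infty(\T^d;\cA_\delta)$ such that \eqref{LS} is not reducible for any $\eps>0$ and any $\omega\in\cO_0$.
\end{theorem}

With one frequency this obstruction is absent, and smallness is not needed.

\begin{theorem}\label{thm:per}
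Let $d=1$, $\eps=1$ and $W\in C^\infty(\T;\cA_\delta)$ with $\delta<2$. Then \eqref{LS} is reducible for almost every $\omega>0$.
\end{theorem}

These results have the following dynamical consequence.

\begin{corollary}\label{cor}
For the frequencies given by Theorem \ref{thm:main} or Theorem \ref{thm:per}, $\cF_\omega$ has an orthonormal basis of smooth eigenfunctions. For all $s\in\R$ and $u_0\in H^s$, the solution of \eqref{LS} with $u(0)=u_0$ is almost periodic in $H^s$ and
\[
c_s^{-1}\|u_0\|_{H^s}\le\|u(t)\|_{H^s}\le c_s\|u_0\|_{H^s}\qquad\forall\, t\in\R .
\]
In the setting of Theorem \ref{thm:main} one can take $c_s=(1+C_s\eta)^2$.
\end{corollary}

KAM methods for such problems were first developed in one space dimension; see \cite{Kuk,DS} and, for unbounded perturbations, \cite{BBM,Bam}. For higher dimensions we mention \cite{EK,GP,Mon}. On spheres, \cite{FG} treats odd perturbations of order less than $1/2$. The strongest earlier result known to us is that of Feola, Gr\'ebert and Nguyen \cite{FGN}, for perturbations of order at most $1/2$ on Zoll manifolds. They observe that their regularization works for all orders less than $1$, and that the restriction comes from the measure estimates. For orders less than $2$, Bambusi, Gr\'ebert, Maspero and Robert \cite{BGMR} proved that Sobolev norms grow more slowly than any power of $t$.

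For periodic systems with growing gaps, pure point spectrum for most frequencies was proved at small coupling in \cite{DS,DLSV}. At large coupling, the general results we know give the absence of absolutely continuous spectrum \cite{How,MR}, or pure point spectrum for randomized models \cite{How}.

\begin{remark}
We leave open the endpoint where $\av W$ has order exactly $1$ and $d\ge2$, and we do not claim that $3/2$ is optimal. As in \cite{FGN}, our data are $C^\infty$, whereas in \cite{FG} they are analytic in $\vphi$ and of finite regularity in $x$. On a general Zoll manifold we do not quantify the dependence of $\eta_0$ on $\gamma$, whereas \cite{FGN} states a rate for orders at most $1/2$.
\end{remark}

\noindent{\bf Scheme of the proof.}
A regularization in the manner of \cite{Wei,BGMR,FGN} conjugates $\cF$ to a constant coefficient operator plus a smoothing remainder. The $\omega$-dependent part of the constant operator can have order $2\rho-1$. For $\rho>1/2$ it is unbounded, so a divisor $\omega\cdot l+\mu(\omega)-\mu'(\omega)$ need not move with $\omega$, and the usual measure estimate breaks down. We replace it by three steps.

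1) To a unit vector $u\in L^2(\T^d\times M)$ we attach its \emph{center} $c(u)=(Du,u)\in\R^d$. If $u$ is an eigenfunction of $\cF_\omega$, then formally $c(u)$ is the gradient in $\omega$ of the eigenvalue. This Hellmann--Feynman identity is classical in Floquet theory \cite{FMR}. We prove that, for most $\omega$, two quasimodes with the same energy have almost the same center. The proof is a trace estimate in the spirit of Wegner \cite{Weg}, with no monotonicity assumption. The good frequencies are defined once, directly from $\cF_\omega$.

2) Multiplication by $e^{\ii m\cdot\vphi}$ translates the center by $m$. Such factors are used in \cite{Eli,Kri} to remove resonances in finite dimension. We use them once, to bring the centers of all approximate eigenfunctions into a single open unit cube.

3) By 1), a resonance with $l\ne0$ would produce two points well inside this cube whose difference is almost $l$, which is impossible. Hence the second Melnikov conditions hold automatically at every KAM step. As in \cite{BBHM,Mon,FGN}, they lose derivatives, which a smoothing remainder can afford.

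This gives Theorem \ref{thm:abs}, which needs neither spectral gaps nor any regularity of the conjugations in $\omega$. Theorem \ref{thm:per} follows by combining it with Floquet's theorem in finite dimension. The example in Theorem \ref{thm:sharp} uses the topological frequency conversion found by Martin, Refael and Halperin \cite{MRH}; see also \cite{CMC}.

\section{Functional setting}

\subsection{Spaces of functions}
By Colin de Verdi\`ere \cite{CdV}, there is a self-adjoint operator $K$ commuting with $\Delta$ such that $K-\sqrt{-\Delta}\in\cA_{-1}$ and ${\rm spec}\,K\subset\N+\lambda$ for some $\lambda\in\R$. A large eigenvalue of $-\Delta$ determines the corresponding eigenvalue of $K$. After a finite rank modification we may therefore assume that $K>0$ and that $K$ is a function of $\Delta$. The $E_k$ are the eigenspaces of $K$, with eigenvalues $\lambda_k$. We have
\[
-\Delta=K^2+Q,\qquad Q\in\cA_0,\qquad [K,Q]=0 .
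\]
On $\S^n$, $n\ge2$, we take $\lambda_k=k+\frac{n-1}2$, and $Q$ is a constant. Since the clusters are disjoint and $Q$ is bounded, there is $c_0>0$ such that
\begin{equation}\label{gap}
{\rm dist}\big({\rm spec}(-\Delta|_{E_k}),{\rm spec}(-\Delta|_{E_{k'}})\big)\ge c_0(\lambda_k+\lambda_{k'}),\qquad k\ne k'.
\end{equation}
Throughout, $\|u\|_{H^s}=\|K^su\|_{L^2}$.

A \emph{basis} will mean an orthonormal basis $(e_a)_{a\ge1}$ of $L^2(M)$ with $(1+K^2)e_a=g_ae_a$ and $g_1\le g_2\le\cdots$. Weyl's law gives the crude bound
\begin{equation}\label{weyl}
a\le C_0\,g_a^n .
\end{equation}
On $\R^d$ we use the sup norm, and $\av x=1+|x|$ for numbers and vectors. The measure on $\T^d$ is normalized. For $u=\sum u_{l,a}e^{\ii l\cdot\vphi}e_a$ and $s\in\Z$ we set
\[
\|u\|_s^2=\sum_{l,a}\max(\av l,g_a)^{2s}|u_{l,a}|^2 ,
\]
and we call $\cH^s$ the corresponding space. Functions on $M$ are regarded as functions independent of $\vphi$. We denote by $P_N$ the projector on the modes with $\max(\av l,g_a)\le N$, and by $\pi_N$ the projector of $L^2(M)$ on the modes with $g_a\le N$. These objects do not depend on the basis.

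For $u\in\cH^1$ with $\|u\|_0=1$ let $c(u)=\big((D_ju,u)\big)_{1\le j\le d}$. For two such vectors,
\begin{equation}\label{center}
c(e^{\ii l\cdot\vphi}u)=c(u)+l,\qquad |c(u)-c(v)|\le2\|u-v\|_1 .
\end{equation}

\subsection{Linear operators}
Given a basis and $R(\vphi)=\sum_lR(l)e^{\ii l\cdot\vphi}$, we put
\[
|R|_s=\sum_{l,a,a'}\max(\av l,g_a,g_{a'})^s\,|R_{aa'}(l)|,\qquad s\in\N .
\]
We say that $R$ is \emph{smoothing} if all these norms are finite. We say that $R$ has \emph{degree at most $N$} if $R_{aa'}(l)=0$ whenever $\max(\av l,g_a,g_{a'})>N$; then $|R|_s\le N^s|R|_0$. The following inequalities are immediate for operators with a single nonzero coefficient, and follow in general by summation:
\begin{gather}
|RS|_s\le|R|_s|S|_s,\qquad |RS|_s\le2^s\big(|R|_s|S|_0+|R|_0|S|_s\big),\label{alg}\\
\|Ru\|_{\pm s}\le|R|_s\|u\|_{\pm s},\qquad \|Rf\|_1\le|R|_{s+1}\|f\|_{-s}\quad\text{if }\pa_\vphi f=0.\label{act}
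\end{gather}
By \eqref{weyl}, the system of norms $|\cdot|_s$ is equivalent, uniformly in the basis, to the system $\sup_\vphi\|\pa_\vphi^\beta R\|_{\cL(H^{-p},H^p)}$, $p\in\N$, $\beta\in\N^d$.

We call the quantities in \eqref{regular} the \emph{bounds} of a regular family. For $s\in\N$, the norm $\|u\|_s$ is equivalent to $\sum_{|\beta|\le s}\|\pa_\vphi^\beta u\|_{L^2(\T^d;H^{2s-2|\beta|})}$. Leibniz' rule thus gives the following facts.

\begin{remark}\label{rem:reg}
Regular families form a group. If $U$ is regular and $s\in\N$, then $\|U\|_{\cL(\cH^s)}\le C_s\mathtt b$ and $|U^{-1}RU|_s\le C_s\mathtt b^2|R|_{s'}$. Here $s'$ depends only on $s,d,n$, and $\mathtt b$ is the maximum of a fixed finite set of bounds of $U$.
\end{remark}

\subsection{Admissible scales}
The operator \eqref{model} is in general not pseudo-differential, so we list the properties that are really used. The map $t\mapsto B(t)=e^{\ii tK}Be^{-\ii tK}$ is $2\pi$-periodic with mean $\av B$. Integration by parts gives
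\begin{equation}\label{I}
\ii[K,I(B)]=B-\av B,\qquad\text{where}\quad I(B):=\frac1{2\pi}\int_0^{2\pi}(t-\pi)B(t)\,dt .
\end{equation}

\begin{definition}\label{def:adm}
An increasing family $(\cB_m)_{m\in\R}$ of Fr\'echet spaces of operators is an \emph{admissible scale} if the following maps are well defined and continuous:
\begin{itemize}
\item[(i)] the inclusions $\cB_m\subset\cB_{m'}$ for $m\le m'$, and $\cB_m\subset\cL(H^{s+m},H^s)$ for all $s$;
\item[(ii)] the commutator $\cB_m\times\cB_{m'}\to\cB_{m+m'-1}$;
\item[(iii)] left and right multiplication by $K^{\pm1}$, from $\cB_m$ to $\cB_{m\pm1}$, and $[Q,\cdot\,]:\cB_m\to\cB_{m-1}$;
\item[(iv)] the maps $B\mapsto B^*$, $[K,B]$, $\av B$, $I(B)$ from $\cB_m$ to itself.
\end{itemize}
\end{definition}

The scale $(\cA_m)$ is admissible by the symbolic calculus and Egorov's theorem \cite{Tay,BGMR}. We prove Theorems \ref{thm:main} and \ref{thm:per} with $(\cA_m)$ replaced by an arbitrary admissible scale.

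This covers \eqref{model}. Indeed, Lemma \ref{lem:model} gives an admissible scale for which $W\in C^\infty(\T^d;\cB_{1+\rho/2})$, with $\rho=0$ if $\alpha\le1$ and with any $\rho\in(2\alpha-2,1)$ otherwise. Also $\av W=0$, because the elements of $E_k$ have the parity of $k$.

\section{An abstract reducibility result and its application to (LS)}

\subsection{Abstract reducibility result}
Fix the integers
\begin{equation}\label{const}
\begin{gathered}
\tau=2(d+n)+7,\qquad q=4n+3,\qquad s_0=q(\tau+2),\\
b=s_0+n+1,\qquad s_*=s_0+b+3,\qquad \kappa=3s_*+3s_0 .
\end{gathered}
\end{equation}
A regular family $U$ is \emph{centered} in the basis $(e_a)$ if there is a translate $\cC$ of $(0,1)^d$ such that
\begin{equation}\label{centered}
{\rm dist}\big(c(Ue_a),\R^d\setminus\cC\big)\ge\frac1{10a^2}\qquad\forall\, a\ge1 .
\end{equation}

\begin{theorem}[Reducibility]\label{thm:abs}
There are $C,\Theta_0>0$, depending only on $M$ and $d$, with the following property. For each $\gamma\in(0,1)$ and each symmetric family $\eps W(\vphi)$ bounded from $\cH^1$ to $\cH^0$, there is a set $\cG_\gamma\subset\R^d$ whose complement has measure at most $C\gamma$ in every translate of $[0,1]^d$, and for which the following holds.

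Let $\omega\in\cG_\gamma$, let $\Theta\ge\Theta_0$ be an integer, and suppose that
\begin{equation}\label{approx}
U^{-1}\cF_\omega U=\omega\cdot D+A+R ,
\end{equation}
where $A={\rm diag}(\Lambda_a)$ in some basis, $\Lambda_a\in\R$, $R$ is smoothing, and $U$ is regular and centered in that basis. Assume
\begin{gather}
\|\eps W\|_{\cL(\cH^1,\cH^0)}\le\gamma\Theta,\qquad \|U\|_{\cL(\cH^1)},\ \|U\|_{\cL(\cH^{s_0})}\le\Theta,\qquad \Theta^{-1}\le\frac{\av{\Lambda_a}}{g_a}\le\Theta,\label{H1}\\
|R|_{s_*}\le\gamma\Theta^{-\kappa}.\label{H2}
\end{gather}
Then there are a unitary family $V(\vphi)$ and a symmetric $\vphi$-independent operator $Z_\infty$ such that
\[
(UV)^{-1}\cF_\omega UV=\omega\cdot D+A+Z_\infty
\]
and, for all $s\in\N$,
\begin{equation}\label{absest}
|V-\Id|_s+\gamma^{-1}|Z_\infty|_s\le\exp\big(C(s,\Theta)\gamma^{-1}|R|_{s+s_*}\big)-1 .
\end{equation}
Suppose in addition that the indices are partitioned into classes, with $|\Lambda_a-\Lambda_{a'}|\ge\Theta^{-1}$ for $a,a'$ in different classes. Then $Z_\infty$ can be chosen with no entries between different classes.
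\end{theorem}

The proof is in Section \ref{sec:kam}. The next lemma shows how to center a given family.

\begin{lemma}\label{lem:center}
Let $U_0$ be regular and let $(e_a)$ be a basis with $|c(U_0e_a)|\le Cg_a$. There are $m_a\in\Z^d$ with $|m_a|\le4|c(U_0e_a)|$ such that $\Gamma={\rm diag}(e^{-\ii m_a\cdot\vphi})$ is regular and $U_0\Gamma$ is centered. For every diagonal $A_0$,
\[
\Gamma^{-1}(\omega\cdot D+A_0)\Gamma=\omega\cdot D+A_0-{\rm diag}(\omega\cdot m_a).
\]
\end{lemma}

\begin{proof}
Put $c_a=c(U_0e_a)$. Since $\sum_a2/(10a^2)<1/2$, for each $j$ there is $\theta_j\in[1/4,3/4]$ such that ${\rm dist}(c_{a,j}-\theta_j,\Z)\ge1/(10a^2)$ for all $a$. Let $\cC=\prod_j(\theta_j-1,\theta_j)$ and define $m_a$ by $c_a-m_a\in\cC$. Then \eqref{centered} follows from \eqref{center}. If $m_{a,j}\ne0$, then $|c_{a,j}|\ge1/4$, so $|m_{a,j}|\le|c_{a,j}|+3/4\le4|c_{a,j}|$. In particular $|m_a|\le4Cg_a$, so $\Gamma$ is regular. The last formula is a direct computation.
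\end{proof}

\subsection{Application to quasi-periodic perturbations}
In the rest of this section we use Propositions \ref{prop:space} and \ref{prop:time}, which are proved independently in Section \ref{sec:reg}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cO_{\eps,\gamma}$ be the set of $\omega\in\cO_0\cap\cG_\gamma$ such that
\begin{equation}\label{dio}
|\omega\cdot l|\ge\gamma|l|^{-d-1}\qquad\forall\, l\in\Z^d\setminus\{0\}.
\end{equation}
Its complement in $\cO_0$ has measure at most $C\gamma$. The constants below are uniform in $\omega\in\cO_{\eps,\gamma}$ and $\eps\le\gamma$. If $Q$ is a constant they are also uniform in $\gamma$.

Proposition \ref{prop:time} gives $U_0^{-1}\cF U_0=\omega\cdot D-\Delta+Z_0+R_0$. Since $Z_0$ is block-diagonal, there is a basis which diagonalizes $-\Delta+Z_0$. By \eqref{U0}, $|c(U_0e_a)|\le C\eta\lambda_k^\rho$ for $e_a\in E_k$. Lemma \ref{lem:center} then gives $|m_a|\le C\eta\lambda_k^\rho$, and \eqref{approx} holds with
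\[
U=U_0\Gamma,\qquad A=-\Delta+Z_0-{\rm diag}(\omega\cdot m_a),\qquad R=\Gamma^{-1}R_0\Gamma .
\]
The families $\Gamma$ and $U$ have uniform bounds, and $|R|_s\le C_s\eps$ by Remark \ref{rem:reg}.

If $e_a\in E_k$, then $\Lambda_a$ lies within $C\eta\lambda_k^\rho$ of ${\rm spec}(-\Delta|_{E_k})$. Hence \eqref{H1} holds with a uniform $\Theta$. By \eqref{gap}, for small $\eta$ and after enlarging $\Theta$, the partition given by the $E_k$ satisfies the separation hypothesis. Finally \eqref{H2} holds if $\eta$ is small.

We apply Theorem \ref{thm:abs} and set
\[
\Psi=(U_0\Gamma V)^{-1},\qquad Z=Z_0-{\rm diag}(\omega\cdot m_a)+Z_\infty .
\]
The operator $\Gamma(\vphi)$ is an isometry of each $H^s$, and $\|\Gamma(\vphi)^{\pm1}-\Id\|_{\cL(H^{s+\rho},H^s)}\le C\eta$. Together with \eqref{U0} and \eqref{absest}, this gives the stated estimates.
\end{proof}

\subsection{Application to periodic perturbations}

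\begin{proof}[Proof of Theorem \ref{thm:per}]
We may assume $1\le\delta<2$. Almost every $\omega>0$ belongs to $\cG_\gamma$ for some $\gamma\in\{1/2,1/3,\dots\}$. Fix such $\omega$ and $\gamma$. Proposition \ref{prop:space} gives
\[
e^{-\ii X}\cF e^{\ii X}=\omega D+K^2+Q+Z_1(\vphi)+R_1(\vphi),
\]
with $Z_1$ block-diagonal of order $\delta$ and $R_1$ smoothing. Let $J$ be a large number; the constants below do not depend on it. Let $E_{\le J}$ be the sum of the $E_k$ with $\lambda_k\le J$, and let $R_1^J$ be the compression of $R_1$ to $E_{\le J}$. Then
\begin{equation}\label{tailJ}
|R_1-R_1^J|_s\le C_{s,p}J^{-p}\qquad\forall\, s,p .
\end{equation}

Consider the Hermitian matrices $B(\vphi)=Q+Z_1(\vphi)$ on each $E_k$ with $\lambda_k>J$, and $B(\vphi)=-\Delta+Z_1(\vphi)+R_1^J(\vphi)$ on $E_{\le J}$. They satisfy $\|\pa_\vphi^jB\|\le C_jh$, with $h=\lambda_k^\delta$ and $h=J^2$ respectively. On each of these spaces solve $\ii\omega Y'=BY$, $Y(0)=\Id$, and write $Y(2\pi)=e^{-2\pi\ii F}$ with $F$ Hermitian and $\|F\|\le1/2$. Then $\Phi(\vphi)=Y(\vphi)e^{\ii\vphi F}$ is unitary and periodic, and
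\[
\Phi^{-1}(\omega D+B)\Phi=\omega D+\omega F,\qquad \|\pa_\vphi^j\Phi\|\le C_jh^j .
\]
Multiplying $\Phi$ on the right by a constant unitary matrix, we may assume that $F$ is diagonal in a given basis $(e_a)$.

Let $\Phi_J$ be the direct sum of these matrices and let $U_0=e^{\ii X}\Phi_J$. By Lemma \ref{lem:flow}, $\pa_\vphi e^{\ii X}$ loses $\delta-1$ derivatives. Hence $|c(U_0e_a)|\le Ch$, where $h$ corresponds to the space containing $e_a$. Lemma \ref{lem:center} now gives \eqref{approx} with
\[
U=U_0\Gamma,\qquad R=(\Phi_J\Gamma)^{-1}(R_1-R_1^J)\Phi_J\Gamma .
\]
Here $\Lambda_a=\lambda_k^2+O(\lambda_k^\delta)$ on $E_k$ if $\lambda_k>J$, and $\Lambda_a=O(J^2)$ on $E_{\le J}$.

The families $\Phi_J$ and $\Gamma$ are regular, and each of their bounds grows at most like a power of $J$. By Remark \ref{rem:reg}, \eqref{H1} holds for large $J$ with an integer $\Theta_0\le\Theta\le J^C$. By the same remark and \eqref{tailJ}, $|R|_{s_*}=O(J^{-p})$ for all $p$. So \eqref{H2} holds for large $J$, and Theorem \ref{thm:abs} gives \eqref{red} with $Z=A+\Delta+Z_\infty$, which has order $\delta$.
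\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The operator $H_\infty=-\Delta+Z$ is self-adjoint on $H^2$ and has compact resolvent. Since $Z$ has order less than $2$, the domain of $H_\infty^p$ is $H^{2p}$ for all $p\in\N$. Hence $H_\infty$ has an orthonormal basis of smooth eigenfunctions $f_j$, whose span is dense in every $H^s$. By interpolation and duality, $e^{-\ii tH_\infty}$ is bounded on $H^s$ uniformly in $t$. It is an isometry if $Z$ is block-diagonal. The claims on solutions follow from $u(t)=\Psi(\omega t)^{-1}e^{-\ii tH_\infty}\Psi(0)u_0$. The functions $e^{\ii l\cdot\vphi}\Psi(\vphi)^{-1}f_j$ form an eigenbasis of $\cF$.
\end{proof}

\section{The regularization step}\label{sec:reg}

The two constructions of this section follow \cite{BGMR} and \cite{FGN}. We give the proofs because we need them for an admissible scale and with an infinitely smoothing remainder.

Operators now depend on $\vphi$ and on parameters, with no regularity in the parameters. Let $\sO^m$ be the set of smooth families all of whose $\vphi$-derivatives are bounded from $H^{s+m}$ to $H^s$, for each $s$, uniformly in $\vphi$ and in the parameters. Let $\sO^{-\infty}=\bigcap_m\sO^m$. Let $\sB^m$ be the set of families which, for every $p$, are the sum of a bounded family in $C^\infty(\T^d;\cB_m)$ and an element of $\sO^{-p}$. The operations of Definition \ref{def:adm} act on the classes $\sB^m$ with the same orders. We write $B\in\eps\sB^m$ if $\eps^{-1}B\in\sB^m$, and $\ad_X\cN=\ii[\cN,X]$.

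\begin{proposition}\label{prop:space}
Let $1\le\delta<2$ and $W\in C^\infty(\T^d;\cB_\delta)$. Let the parameters be $\eps\in(0,1]$ and $\omega$ in a bounded set. There is a symmetric $X\in\eps\sB^{\delta-1}$ such that
\[
e^{-\ii X}\cF e^{\ii X}=\omega\cdot D-\Delta+Z_1(\vphi)+R_1(\vphi),
\]
where $Z_1$ is symmetric and block-diagonal, $Z_1-\eps\av W\in\eps\sB^{2\delta-2}$ and $R_1\in\eps\sO^{-\infty}$.
\end{proposition}

\begin{proof}
Let $\sigma=2-\delta\in(0,1]$. Note that $\ad_Y\cF\in\eps\sB^m$ for $Y\in\eps\sB^{m-1}$. For symmetric $X\in\eps\sB^{\delta-1}$ put $F(X)=e^{-\ii X}\cF e^{\ii X}-\omega\cdot D+\Delta$. By Lemma \ref{lem:flow}, $F(X)\in\eps\sB^\delta$. If $Y\in\eps\sB^{m-1}$ is symmetric and $m\le\delta$, then
\begin{equation}\label{incr1}
F(X+Y)-F(X)-\ii[K^2,Y]\in\eps\sB^{m-\sigma}.
\end{equation}
To see this, subtract the two expansions \eqref{lie}. Besides $\ii[K^2,Y]$, the terms with one commutator give $\omega\cdot\pa_\vphi Y+\ii[Q+\eps W,Y]\in\eps\sB^{m-\sigma}$. A term with $p\ge2$ commutators contains $Y$ at least once, so it lies in $\eps\sB^{m-(p-1)\sigma}$.

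Set $X_0=0$, and suppose that $B_j:=F(X_j)-\av{F(X_j)}\in\eps\sB^{\delta-j\sigma}$. Define
\[
Y_j=-\tfrac14\big(K^{-1}I(B_j)+I(B_j)K^{-1}\big)\in\eps\sB^{\delta-j\sigma-1},\qquad X_{j+1}=X_j+Y_j .
\]
By \eqref{I},
\[
\ii[K^2,Y_j]+B_j=-\tfrac14\big([K,B_j]K^{-1}-K^{-1}[K,B_j]\big)\in\eps\sB^{\delta-j\sigma-1}.
\]
So \eqref{incr1} gives
\begin{equation}\label{incr2}
F(X_{j+1})-\av{F(X_j)}\in\eps\sB^{\delta-(j+1)\sigma},
\end{equation}
and the induction continues. Let $X\sim\sum_jY_j$ as in Lemma \ref{lem:borel}. By \eqref{incr1}, $F(X)-F(X_j)\in\eps\sB^{\delta-j\sigma}$ for all $j$. Therefore, with $Z_1=\av{F(X)}$, we have $R_1=F(X)-Z_1\in\eps\sO^{-\infty}$. The claim on $Z_1-\eps\av W$ follows from \eqref{incr2} with $j=0$, since $\delta-\sigma=2\delta-2$.
\end{proof}

In the next statement the parameters are $(\eps,\gamma,\omega)$, with $\eta=\eps/\gamma\le1$ and $\omega\in\cO_0$ satisfying \eqref{dio}. If $Q$ is not a constant, $\gamma$ is kept fixed.

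\begin{proposition}\label{prop:time}
Assume \eqref{hyp} for an admissible scale. There is a regular family $U_0$, with uniform bounds, such that
\[
U_0^{-1}\cF U_0=\omega\cdot D-\Delta+Z_0+R_0(\vphi).
\]
Here $Z_0\in\eps\sB^\rho$ is symmetric, block-diagonal and independent of $\vphi$, and $R_0\in\eps\sO^{-\infty}$. Moreover
\begin{equation}\label{U0}
\begin{gathered}
\|U_0^{\pm1}\|_{\cL(H^s)}\le1+C_s\eps,\\
\|U_0^{\pm1}-\Id\|_{\cL(H^{s+\rho},H^s)}+\|\pa_\vphi U_0\|_{\cL(H^{s+\rho},H^s)}\le C_s\eta .
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:space} with $\delta=1+\rho/2$. Then $Z_1\in\eps\sB^\rho$. Put $\cN=\omega\cdot D-\Delta+Z_1$ and $\sigma=1-\rho$. Let $\mathsf T^m$ be the set of symmetric block-diagonal $Y\in\eta\sB^m$ such that $\omega\cdot\pa_\vphi Y\in\eps\sB^m$. For $Y\in\mathsf T^m$,
\[
\ad_Y\cN-\omega\cdot\pa_\vphi Y=\ii[Q+Z_1,Y]\in\eps\sB^{m-\sigma},
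\]
because either $[Q,Y]=0$ or $\gamma$ is fixed. For $T\in\mathsf T^\rho$ the operator $G(T)=e^{-\ii T}\cN e^{\ii T}-\omega\cdot D+\Delta$ is block-diagonal, and it lies in $\eps\sB^\rho$ by Lemma \ref{lem:flow}. Subtracting two expansions \eqref{lie} as before, we get
\begin{equation}\label{incr3}
G(T+Y)-G(T)-\omega\cdot\pa_\vphi Y\in\eps\sB^{m-\sigma},\qquad Y\in\mathsf T^m,\quad m\le\rho .
\end{equation}

Denote the mean over $\T^d$ by a bar. Set $T_0=0$, and suppose that $B_j:=G(T_j)-\overline{G(T_j)}\in\eps\sB^{\rho-j\sigma}$. By Fourier series and \eqref{dio}, the zero mean solution of $\omega\cdot\pa_\vphi Y_j=-B_j$ lies in $\mathsf T^{\rho-j\sigma}$. With $T_{j+1}=T_j+Y_j$, \eqref{incr3} gives $B_{j+1}\in\eps\sB^{\rho-(j+1)\sigma}$.

Apply Lemma \ref{lem:borel} to $(\eta^{-1}Y_j)$ and to $(\eps^{-1}\omega\cdot\pa_\vphi Y_j)$ with the same cutoffs. We obtain $T$ with $T-T_j\in\mathsf T^{\rho-j\sigma}$ for all $j$. By \eqref{incr3}, $G(T)-\overline{G(T)}\in\eps\sO^{-\infty}$. We set
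\[
U_0=e^{\ii X}e^{\ii T},\qquad Z_0=\overline{G(T)},\qquad R_0=G(T)-Z_0+e^{-\ii T}R_1e^{\ii T}.
\]
The estimates follow from Lemma \ref{lem:flow}, Remark \ref{rem:reg}, and the fact that $e^{\ii T}$ is an isometry of each $H^s$.
\end{proof}

\section{The iterative reducibility scheme}\label{sec:kam}

We now prove Theorem \ref{thm:abs}. The constant $\Theta_0$ is increased finitely many times, in a way that depends only on $d$, $n$ and $C_0$.

\subsection{The set of frequencies}

\begin{lemma}\label{lem:pencil}
Let $H,B$ be Hermitian $p\times p$ matrices and let $\zeta>0$. Let $\Pi(t)$ be the spectral projector of $H+tB$ on $[-\zeta,\zeta]$. Then
\[
\int_\R\|\Pi(t)B\Pi(t)\|^2\,dt\le2\pi\zeta\,p\,\|B\| .
\]
\end{lemma}

\begin{proof}
Let $f(x)=\arctan(x/\zeta)$ and $h(t)={\rm tr}\big(Bf(H+tB)\big)$, so that $|h|\le\frac\pi2p\|B\|$. In an orthonormal eigenbasis of $H+tB$, with eigenvalues $x_i$, the formula for the derivative of a matrix function gives
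\[
h'(t)=\sum_{i,j}\frac{f(x_i)-f(x_j)}{x_i-x_j}\,|B_{ij}|^2 ,
\]
where the quotient means $f'(x_i)$ if $x_i=x_j$. All the quotients are positive. They are at least $1/(2\zeta)$ when $|x_i|,|x_j|\le\zeta$. Hence $\|\Pi(t)B\Pi(t)\|^2\le2\zeta h'(t)$, and we integrate.
\end{proof}

For an integer $N\ge1$ let $\cF_N=P_N\cF_\omega P_N$. On ${\rm Ran}P_N\otimes{\rm Ran}P_N$ consider
\[
\mathcal T_N(\omega)=\cF_N\otimes\Id-\Id\otimes\cF_N,\qquad B_j=\pa_{\omega_j}\mathcal T_N=D_j\otimes\Id-\Id\otimes D_j .
\]
The matrix $\mathcal T_N$ is Hermitian and affine in $\omega$. Its size is at most $CN^{2(d+n)}$, and $\|B_j\|\le2N$. Let $\Pi^N(\omega)$ be its spectral projector on $[-\gamma N^{2-\tau},\gamma N^{2-\tau}]$. We define
\[
\cG_\gamma=\big\{\omega\in\R^d:\ \|\Pi^N(\omega)B_j\Pi^N(\omega)\|\le N^{-1}\ \text{ for all }N\ge1,\ 1\le j\le d\big\}.
\]
We apply Lemma \ref{lem:pencil} in the variable $\omega_j$, then Chebyshev's inequality and Fubini's theorem. In a unit cube, the condition indexed by $(N,j)$ removes a set of measure at most
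\[
CN^2\cdot\gamma N^{2-\tau}\cdot N^{2(d+n)}\cdot N=C\gamma N^{-2}.
\]
Summing over $N$ and $j$ gives the measure estimate of Theorem \ref{thm:abs}.

From now on $\omega\in\cG_\gamma$ is fixed and the hypotheses of the theorem are in force.

\begin{lemma}[Centers of quasimodes]\label{lem:quasi}
Let $r\ge\Theta$ be an integer and $E\in\R$. Suppose that $u_1,u_2$ satisfy
\[
\|u_i\|_0=1,\qquad\|u_i\|_{s_0}\le r^{s_0+1},\qquad\|(\cF-E)u_i\|_0\le2\gamma r^{-s_0}.
\]
Then $|c(u_1)-c(u_2)|\le21\,r^{-q}$.
\end{lemma}

\begin{proof}
Let $N=r^q$, so that $r^{s_0}=N^{\tau+2}$, and let $v_i=P_Nu_i$. Since $s_0\ge2\tau+5$,
\begin{equation}\label{tail}
\|u_i-v_i\|_1\le N^{1-s_0}r^{s_0+1}\le N^{-\tau-1}.
\end{equation}
The projector $P_N$ commutes with $\omega\cdot D-\Delta$. Hence
\[
(\cF_N-E)v_i=P_N(\cF-E)u_i-P_N\eps W(u_i-v_i),
\]
and by \eqref{H1} this vector has norm at most $2\gamma N^{-\tau}$. For $z=v_1\otimes v_2$ we get $\|\mathcal T_Nz\|\le4\gamma N^{-\tau}$, and so $\|z-\Pi^Nz\|\le4N^{-2}$. As $\omega\in\cG_\gamma$,
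\[
|(B_jz,z)|\le N^{-1}+2\cdot2N\cdot4N^{-2}=17N^{-1}.
\]
On the other hand,
\[
(B_jz,z)=(D_jv_1,v_1)\|v_2\|_0^2-(D_jv_2,v_2)\|v_1\|_0^2 .
\]
By \eqref{tail}, $|c_j(u_i)-(D_jv_i,v_i)|\le N^{-2}$ and $1-\|v_i\|_0^2\le N^{-2}$. Also $|(D_jv_i,v_i)|\le N$. Thus $(B_jz,z)$ differs from $c_j(u_1)-c_j(u_2)$ by at most $4N^{-1}$.
\end{proof}

\subsection{Control of the small divisors}
We fix the partition of the indices in Theorem \ref{thm:abs}, taking a single class if none is given. An operator is in \emph{normal form} if it is symmetric, independent of $\vphi$, and has no entries between different classes.

Let $N\ge\Theta^3$ be an integer. We call $(V,Z,P)$ a \emph{reduction at scale $N$} if $V(\vphi)$ is unitary, $V-\Id$ and $P$ are smoothing, $Z$ is in normal form and of degree at most $N$, and
\begin{gather}
V^{-1}(\omega\cdot D+A+R)V=\omega\cdot D+A+Z+P,\label{R1}\\
|V-\Id|_{s_0+1}+\gamma^{-1}\big(|Z|_{s_0+1}+|R|_{s_0+1}\big)\le\Theta^{-3s_0},\qquad|P|_0\le\gamma N^{-s_0}.\label{R2}
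\end{gather}
In this case $A+Z$ leaves ${\rm Ran}\,\pi_N$ invariant.

\begin{lemma}[Second Melnikov conditions]\label{lem:mel}
Let $(V,Z,P)$ be a reduction at scale $N$, and let $\mu,\mu'$ be eigenvalues of $A+Z$ on ${\rm Ran}\,\pi_N$. Then
\[
|\omega\cdot l+\mu-\mu'|\ge\gamma N^{-s_0}\qquad\text{for all }l\in\Z^d\setminus\{0\}\text{ with }\av l\le N .
\]
\end{lemma}

\begin{proof}
{\bf Step 1: the centers stay in the cube.} Let $f\in{\rm Ran}\,\pi_N$ be a unit vector with $(A+Z)f=\mu f$. We claim that
\begin{equation}\label{incube}
{\rm dist}\big(c(UVf),\R^d\setminus\cC\big)\ge N^{-4n-2}.
\end{equation}
Choose an integer $r\in[2\Theta\av\mu,3\Theta\av\mu]$. Since $\av\mu\le\Theta N+1$, we have $r\le N^2$. Let $\mathcal I=\{a:|\Lambda_a-\mu|\le1\}$. For $a\in\mathcal I$ we have $\av\mu/2\le\av{\Lambda_a}\le2\av\mu$, so \eqref{H1} gives
\begin{equation}\label{window}
\frac r{6\Theta^2}\le g_a\le r,\qquad a\in\mathcal I .
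\end{equation}
Let $f_{\mathcal I}$ be the projection of $f$ on these modes. For $a\notin\mathcal I$, the identity $(\Lambda_a-\mu)f_a=-(Zf)_a$ gives $|f_a|\le|(Zf)_a|$. By \eqref{act} and \eqref{R2},
\[
\|f\|_{\pm s_0}\le\|f_{\mathcal I}\|_{\pm s_0}+\tfrac12\|f\|_{\pm s_0}.
\]
Hence, if $h=f$ or if $h=e_a$ with $a\in\mathcal I$,
\[
\|h\|_{s_0}\le2r^{s_0},\qquad\|h\|_{-s_0}\le2(6\Theta^2/r)^{s_0}\le\Theta^{3s_0}r^{-s_0}.
\]
By \eqref{H1}, \eqref{act} and \eqref{R2}, it follows that
\begin{equation}\label{hbounds}
\|Uh\|_{s_0}\le r^{s_0+1},\qquad\|(V-\Id)h\|_1+\gamma^{-1}\big(\|Zh\|_0+\|Rh\|_0\big)\le r^{-s_0}.
\end{equation}
In particular $\|(A-\mu)f\|_0=\|Zf\|_0\le\gamma r^{-s_0}$. So there is $a\in\mathcal I$ with $|\Lambda_a-\mu|\le\gamma r^{-s_0}$. By \eqref{approx},
\[
(\cF-\mu)Uf=U(R-Z)f,\qquad(\cF-\mu)Ue_a=U(R+\Lambda_a-\mu)e_a .
\]
Thus Lemma \ref{lem:quasi} applies to $Uf$ and $Ue_a$, and $|c(Uf)-c(Ue_a)|\le21r^{-q}$. By \eqref{center} and \eqref{hbounds},
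\[
|c(UVf)-c(Uf)|\le2\Theta r^{-s_0}\le r^{-q}.
\]
Finally $a\le C_0r^n$ by \eqref{weyl} and \eqref{window}. By \eqref{centered}, the distance in \eqref{incube} is therefore at least
\[
\frac1{10C_0^2r^{2n}}-22r^{-q}\ge r^{-2n-1}\ge N^{-4n-2}.
\]

{\bf Step 2: there is no resonance.} Suppose that $|\omega\cdot l+\mu-\mu'|<\gamma N^{-s_0}$ with $l\ne0$ and $\av l\le N$. Let $f,f'\in{\rm Ran}\,\pi_N$ be unit eigenvectors for $\mu,\mu'$. Put $u_1=UV(e^{\ii l\cdot\vphi}f)$ and $u_2=UVf'$. Then $\|u_i\|_{s_0}\le2\Theta N^{s_0}\le N^{s_0+1}$. By \eqref{approx} and \eqref{R1},
\[
(\cF-\mu')u_1=e^{\ii l\cdot\vphi}UV(\omega\cdot l+\mu-\mu'+P)f,\qquad(\cF-\mu')u_2=UVPf' .
\]
Both vectors have norm at most $2\gamma N^{-s_0}$. Lemma \ref{lem:quasi} with $r=N$, together with \eqref{center}, gives
\[
|l+c(UVf)-c(UVf')|\le21N^{-4n-3}.
\]
But $|l|\ge1$, and $|c(UVf)-c(UVf')|\le1-2N^{-4n-2}$ by \eqref{incube}. This is a contradiction, since $N>11$.
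\end{proof}

\subsection{The KAM step}

\begin{lemma}\label{lem:step}
Let $(V,Z,P)$ be a reduction at scale $N$, and assume $\sigma:=\gamma^{-1}N^b|P|_0\le1$. There are a symmetric $S$ and an operator $Z'$ in normal form, both of degree at most $N$, such that $|S|_0\le\sigma$, $|Z'|_0\le|P|_0$ and
\[
e^{-\ii S}(\omega\cdot D+A+Z+P)e^{\ii S}=\omega\cdot D+A+Z+Z'+P_+ .
\]
For all $s\in\N$, with $C_s$ depending only on $s$,
\begin{equation}\label{newrem}
|P_+|_s+N^s|P_+|_0\le2|P|_s+C_s\sigma\big(|P|_s+N^s|P|_0\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $P=P^\le+P^>$, where $P^\le$ is the part of degree at most $N$. Let $Z'$ consist of the entries of $P^\le$ with $l=0$ and both indices in the same class. We solve the homological equation
\begin{equation}\label{homo}
\ii[\omega\cdot D+A+Z,S]=Y:=Z'-P^\le .
\end{equation}
Diagonalize $A+Z$ on ${\rm Ran}\,\pi_N$, class by class. Then \eqref{homo} asks us to divide each entry of $Y(l)$ by a number $\ii(\omega\cdot l+\mu-\mu')$. There are three cases.
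\begin{itemize}
\item If $l\ne0$, this number has modulus at least $\gamma N^{-s_0}$ by Lemma \ref{lem:mel}.
\item If $l=0$ and the classes differ, its modulus is at least $\Theta^{-1}-2|Z|_0\ge\gamma N^{-s_0}$.
\item If $l=0$ and the classes agree, the entry of $Y$ is zero, and we set the entry of $S$ equal to zero.
\end{itemize}
The solution $S$ is symmetric, and $\|S(l)\|_{HS}\le\gamma^{-1}N^{s_0}\|Y(l)\|_{HS}$ in Hilbert--Schmidt norm. The sum of the moduli of the entries of a $p\times p$ matrix lies between its Hilbert--Schmidt norm and $p$ times that norm. Here $p\le C_0N^n\le N^{n+1}$ and $|Y|_s\le|P|_s$. Hence $|S|_0\le\sigma$.

By \eqref{homo},
\[
P_+=P^>+\big(e^{-\ii S}Pe^{\ii S}-P\big)+\int_0^1\big(e^{-\ii tS}Ye^{\ii tS}-Y\big)\,dt .
\]
We have $|P^>|_s+N^s|P^>|_0\le2|P|_s$. The power $S^j$ has degree at most $jN$, so for $|t|\le1$
\[
|e^{\ii tS}-\Id|_s\le\sum_{j\ge1}\frac{(jN)^s\sigma^j}{j!}\le C_sN^s\sigma .
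\]
Now \eqref{newrem} follows from the second inequality in \eqref{alg}.
\end{proof}

\subsection{Iteration and proof of Theorem \ref{thm:abs}}
Put $N_j=2^j\Theta^3$ and $\theta=\Theta^{-3s_0}$. We start from $(V^{(0)},Z^{(0)},R^{(0)})=(\Id,0,R)$ and set $\sigma_j=\gamma^{-1}N_j^b|R^{(j)}|_0$. We prove by induction that $(V^{(j)},Z^{(j)},R^{(j)})$ is a reduction at scale $N_j$ with $\sigma_j\le2^{-j-1}$. Lemma \ref{lem:step} then provides $S_j$, $Z'_j$ and $R^{(j+1)}$, and we set
\[
V^{(j+1)}=V^{(j)}e^{\ii S_j},\qquad Z^{(j+1)}=Z^{(j)}+Z'_j .
\]

Assume the claim for all indices $i<j$. Fix $s$ and let $x_i=|R^{(i)}|_s+(N_i/2)^s|R^{(i)}|_0$. By \eqref{newrem}, $x_{i+1}\le2(1+C_s\sigma_i)x_i$ for $i<j$. Since $\sum_{i<j}\sigma_i\le1$ and $x_0\le2(N_0/2)^s|R|_s$, we obtain
\begin{equation}\label{decay}
|R^{(i)}|_0\le C_s2^{-i(s-1)}|R|_s,\qquad i\le j,\quad s\in\N,
\end{equation}
where $C_s$ depends only on $s$. Take $s=s_*$ and use \eqref{const} and \eqref{H2}. For $i\le j$,
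\[
N_i^{s_0+1}\sigma_i=\gamma^{-1}N_i^{s_*-2}|R^{(i)}|_0\le C2^{-i}\Theta^{3s_*-6-\kappa}\le2^{-i}\theta/10 .
\]
In particular $\sigma_j\le2^{-j-1}$ and $|R^{(j)}|_0\le\gamma N_j^{-s_0}$. Moreover $\sum_{i<j}|S_i|_{s_0+1}$ and $\gamma^{-1}|Z^{(j)}|_{s_0+1}$ are at most $\theta/5$. By \eqref{alg},
\[
|V^{(j)}-\Id|_{s_0+1}\le e^{\theta/5}-1\le2\theta/5 .
\]
Also $\gamma^{-1}|R|_{s_0+1}\le\theta/5$. Thus \eqref{R2} holds and the induction is complete.

Now \eqref{decay} holds for all $i$ and all $s$. Using it with $s+b+2$ in place of $s$, we get
\[
|S_i|_s+\gamma^{-1}|Z'_i|_s\le2N_i^s\sigma_i\le C(s,\Theta)\,2^{-i}\gamma^{-1}|R|_{s+s_*}.
\]
By \eqref{alg}, $V^{(j)}-\Id$ and $Z^{(j)}$ converge in every norm $|\cdot|_s$, and the limits $V-\Id$ and $Z_\infty$ satisfy \eqref{absest}. The family $V$ is unitary and $Z_\infty$ is in normal form. Since $|R^{(j)}|_0\to0$, we can pass to the limit in \eqref{R1} applied to smooth functions. This proves Theorem \ref{thm:abs}.\qed

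\section{Perturbations of order greater than one}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $L=(L_1,L_2,L_3)$ be the angular momenta in the first three coordinates of $\R^{n+1}$. They commute with $K$. For $y,y'\in\R^3$, with the Euclidean norm,
\[
[y\cdot L,y'\cdot L]=\ii(y\times y')\cdot L,\qquad\|y\cdot L\|_{\cL(E_k)}=k|y| .
\]
Let $\nu:\T^2\to\S^2$ be obtained by normalizing the nowhere vanishing vector
\[
(\sin\vphi_1,\ \sin\vphi_2,\ 1-\cos\vphi_1-\cos\vphi_2).
\]
The south pole is a regular value with exactly one preimage, so $\deg\nu=\pm1$. We take
\[
W(\vphi)=K^{\delta-1}\,\nu(\vphi_1,\vphi_2)\cdot L .
\]
Fix $\eps>0$ and $\omega\in\cO_0$, and suppose that \eqref{LS} is reducible.

{\bf Step 1: an upper bound.} Let $\cU(t,\vphi)$ be the propagator of $-\Delta+\eps W(\vphi+\omega t)$. It preserves each $E_k$, and
\[
\cU(t,\vphi)=\Psi(\vphi+\omega t)^{-1}e^{-\ii t(-\Delta+Z)}\Psi(\vphi).
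\]
Writing $\pa_j=\pa_{\vphi_j}$, we get
\[
\pa_2\cU=\big((\pa_2\Psi^{-1})\Psi\big)(\vphi+\omega t)\,\cU+\Psi(\vphi+\omega t)^{-1}e^{-\ii t(-\Delta+Z)}\pa_2\Psi(\vphi).
\]
By \eqref{regular}, $\|\pa_2\cU\|_{\cL(E_k)}\le Ck^2$ for $k\ge1$, uniformly in $t$ and $\vphi$.

Let $\lambda=\eps\lambda_k^{\delta-1}$. On $E_k$ we have $\cU(y\cdot L)\cU^{-1}=(gy)\cdot L$, where $g(t,\vphi)\in SO(3)$ is the flow of $y'=\lambda\nu(\vphi+\omega t)\times y$. Differentiating this identity gives $\|\pa_2g\|\le2\|\pa_2\cU\|_{\cL(E_k)}$. Define $\Omega(t,\vphi)\in\R^3$ by $(\pa_2g)g^{-1}y=\Omega\times y$. Then
\begin{equation}\label{Omega}
\sup_{t,\vphi}|\Omega|\le Ck^2,\qquad\pa_t\Omega=\lambda\,\pa_2\nu+\lambda\,\nu\times\Omega ,
\end{equation}
where $\nu$ and $\pa_2\nu$ are evaluated at $\vphi+\omega t$.

{\bf Step 2: an almost invariant section.} We use an adiabatic iteration, as in \cite{Ber}. A dot denotes $\omega\cdot\pa_\vphi$. Set
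\[
y_0=\nu,\qquad z_p=\nu-\lambda^{-1}y_p\times\dot y_p,\qquad y_{p+1}=z_p/|z_p| .
\]
By induction on $p$, as $\lambda\to\infty$ the map $y_p:\T^2\to\S^2$ is well defined and bounded in every $C^j$, and $y_{p+1}-y_p=O(\lambda^{-p-1})$ in every $C^j$. Since $(y_p\times\dot y_p)\times y_p=\dot y_p$,
\[
\xi:=\dot y_p-\lambda\nu\times y_p=-\lambda z_p\times y_p=-\lambda|z_p|(y_{p+1}-y_p)\times y_p=O(\lambda^{-p}).
\]
Fix $p$ with $p(\delta-1)>2$ and write $y=y_p$. For large $k$ we have $\deg y=\deg\nu$.

{\bf Step 3: the contradiction.} By \eqref{Omega},
\begin{equation}\label{drift}
\pa_t\big(\Omega(t,\vphi)\cdot y(\vphi+\omega t)\big)=(\lambda\,\pa_2\nu\cdot y)(\vphi+\omega t)+\Omega(t,\vphi)\cdot\xi(\vphi+\omega t).
\end{equation}
As $\pa_2y\perp y$, we have $\lambda\nu\cdot\pa_2y=\big(y\times(\lambda\nu\times y)\big)\cdot\pa_2y=\big(y\times(\dot y-\xi)\big)\cdot\pa_2y$. Integration by parts with respect to $d\vphi_1d\vphi_2$ gives
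\[
\int_{\T^2}\lambda\,\pa_2\nu\cdot y=-\omega_1\int_{\T^2}y\cdot(\pa_1y\times\pa_2y)+O(\lambda^{-p})=-4\pi\omega_1\deg\nu+O(\lambda^{-p}).
\]
Now integrate \eqref{drift} over $\T^2$, average over $t\in[0,T]$ and let $T\to\infty$. The left-hand side tends to $0$ because $\Omega$ is bounded. We obtain $4\pi\omega_1\le Ck^2\lambda^{-p}$. The right-hand side tends to $0$ as $k\to\infty$, while $\omega_1\ge1/2$. This is a contradiction.
\end{proof}

\begin{remark}
The same proof excludes unitary conjugations which are only $C^1$ in $\vphi$, with any finite loss of derivatives. The example conserves all Sobolev norms, so the obstruction concerns reducibility only.
\end{remark}

\appendix
\section{Technical lemmata}

We use the notation of Section \ref{sec:reg}.

\begin{lemma}\label{lem:flow}
Let $0\le r<1$ and let $X\in\eta\sB^r$ be symmetric, where $\eta\in(0,1]$ may depend on the parameters. For $|t|\le1$ the family $e^{\ii tX}$ is regular, and for all $s$ and all $\beta\ne0$
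\begin{gather*}
\|e^{\ii tX}\|_{\cL(H^s)}\le1+C_s\eta,\qquad\|e^{\ii tX}-\Id\|_{\cL(H^{s+r},H^s)}\le C_s\eta,\\
\|\pa_\vphi^\beta e^{\ii tX}\|_{\cL(H^{s+r|\beta|},H^s)}\le C_{s,\beta}\,\eta .
\end{gather*}
If $\cN=\omega\cdot D-\Delta+B$ with $B\in\sB^2$, and $\ad_X\cN\in\eps\sB^m$, then for all $J\ge0$
\begin{equation}\label{lie}
e^{-\ii X}\cN e^{\ii X}-\sum_{p=0}^J\frac1{p!}\ad_X^p\cN\in\eps\sB^{m-J(1-r)}.
\end{equation}
\end{lemma}

\begin{proof}
Since $[K,X]\in\eta\sO^r$, the operator $[K^s,X]K^{-s}$ has norm at most $C_s\eta$ on $L^2$ for $s\in\N$. The same bound holds for the compressions of $X$ to ${\rm Ran}\,\pi_N$. By Gronwall's inequality, their flows have norm at most $e^{C_s\eta|t|}$ on $H^s$. By Duhamel's formula these flows converge on smooth functions, as $N\to\infty$, to the unitary group $e^{\ii tX}$. Interpolation and duality give the first estimate for all real $s$. The other two follow from
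\[
e^{\ii tX}-\Id=\ii\int_0^te^{\ii t'X}X\,dt',\qquad\pa_{\vphi_j}e^{\ii tX}=\ii\int_0^te^{\ii(t-t')X}(\pa_{\vphi_j}X)e^{\ii t'X}\,dt'
\]
and induction on $|\beta|$.

For $p\ge1$ we have $\ad_X^p\cN\in\eps\sB^{m-(p-1)(1-r)}$. By Taylor's formula, the left-hand side of \eqref{lie} equals
\[
\mathcal R_J=\frac1{J!}\int_0^1(1-t)^Je^{-\ii tX}(\ad_X^{J+1}\cN)e^{\ii tX}\,dt .
\]
So $\eps^{-1}\pa_\vphi^\beta\mathcal R_J$ loses at most $m-J(1-r)+r|\beta|$ derivatives, uniformly. Write $\mathcal R_J=\sum_{J<p\le J'}\ad_X^p\cN/p!+\mathcal R_{J'}$. Choosing $J'$ large in terms of $\beta$ shows that $\mathcal R_J\in\eps\sO^{m-J(1-r)}$ for every $J$. The same identity, with $J'$ arbitrarily large, then gives \eqref{lie}.
\end{proof}

\begin{lemma}\label{lem:borel}
Let $Y_j\in\sB^{m_j}$, with $m_j$ decreasing to $-\infty$. Let $\chi_j$ be the spectral projector of $K$ on $(r_j,\infty)$. If the $r_j$ are large enough, then $Y=\sum_j\chi_jY_j\chi_j$ satisfies $Y-\sum_{j<J}Y_j\in\sB^{m_J}$ for all $J$. We write $Y\sim\sum_jY_j$. If all the $Y_j$ are symmetric, or block-diagonal, then so is $Y$.
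\end{lemma}

\begin{proof}
We have $\|\chi_j\|_{\cL(H^{s+1},H^s)}\le1/r_j$. So for large $r_j$, independent of the parameters,
\[
\|\pa_\vphi^\beta(\chi_jY_j\chi_j)\|_{\cL(H^{s+m_j+1},H^s)}\le2^{-j}\qquad\text{for }|s|,|\beta|\le j .
\]
Then $\sum_{j\ge J'}\chi_jY_j\chi_j\in\sO^{m_{J'}+1}$ for all $J'$. Since $Y_j-\chi_jY_j\chi_j\in\sO^{-\infty}$, the claim follows.
\end{proof}

Let $S^m(\R)$ be the Fr\'echet space of smooth functions with $|f^{(j)}(x)|\le C_j\av x^{m-j}$ for all $j$. On $\S^2$ put $L_3=-\ii\pa_\phi$. Its spectrum is $\Z$, so $(-\ii\pa_\phi)^\alpha=f(L_3)$ for some $f\in S^\alpha(\R)$.

\begin{lemma}\label{lem:model}
On $\S^2$ there is an admissible scale $(\cB_m)$ such that the operator \eqref{model} lies in $C^\infty(\T^d;\cB_\delta)$. Here $\delta=1$ if $\alpha\le1$, and $\delta>\alpha$ is arbitrary if $\alpha>1$.
\end{lemma}

\begin{proof}
Since $L_3$ commutes with $K$ and $|L_3|\le K$, the map $A\otimes f\mapsto Af(L_3)$ extends continuously from the completed projective tensor product $\cA_{m-1}\widehat\otimes S^1(\R)$ to $\cL(H^{s+m},H^s)$. Let $\cB_m$ be its image, with the quotient topology. It suffices to define the operations of Definition \ref{def:adm} on elementary tensors, by continuous multilinear formulas. All of them except the adjoint and the commutator act on the factor $A$ alone.

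For these two, decompose $A=\sum_{h\in\Z}A_h$ in Fourier series with respect to the rotations about the axis, so that $[L_3,A_h]=hA_h$. Every seminorm of $A_h$ decays faster than any power of $h$, with constants controlled by seminorms of $A$. Moreover $f(L_3)A_h=A_hf_h(L_3)$, where $f_h=f(\cdot+h)$. Hence
\[
\big(Af(L_3)\big)^*=\sum_h(A^*)_h\,\bar f_h(L_3).
\]
Likewise, for $A\in\cA_{m-1}$, $B\in\cA_{m'-1}$ and $f,g\in S^1(\R)$,
\begin{align*}
[Af(L_3),Bg(L_3)]={}&\sum_{h,h'}[A_h,B_{h'}](L_3+\ii)\,\Big(\frac{f_{h'}g}{\cdot+\ii}\Big)(L_3)\\
&+\sum_{h,h'}B_{h'}A_h\,\big((f_{h'}-f)g-f(g_h-g)\big)(L_3).
\end{align*}
In both sums the operator factor lies in $\cA_{m+m'-2}$. The function lies in $S^1(\R)$, with seminorms growing polynomially in $h,h'$. So the series converge in $\cB_{m+m'-1}$, and the scale is admissible.

Left multiplication $\cA_0\times\cB_m\to\cB_m$ is continuous, and $\Id\in\cB_1$. It therefore remains to show that $f(L_3)\in\cB_\delta$ for $f\in S^\alpha(\R)$. This is clear if $\alpha\le1$.

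If $\alpha>1$, take a dyadic decomposition $f=\sum_{j\ge0}f^{[j]}$. Here $f^{[0]}$ has compact support and, for $j\ge1$, $f^{[j]}$ is supported in $2^{j-1}\le|x|\le2^{j+1}$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[1/2,\infty)$. Since $|L_3|\le K$, for $j\ge1$
\[
f^{[j]}(L_3)=2^{j(\alpha-\delta)}\cdot2^{j(\delta-1)}\chi(2^{-j}K)\cdot2^{j(1-\alpha)}f^{[j]}(L_3).
\]
The functions $2^{j(1-\alpha)}f^{[j]}$ are bounded in $S^1(\R)$. The operators $2^{j(\delta-1)}\chi(2^{-j}K)$ are bounded in $\cA_{\delta-1}$, because $g\mapsto g(K)$ is continuous from $S^m(\R)$ to $\cA_m$ \cite[Ch.~XII]{Tay}. As $\delta>\alpha$, the series converges in $\cB_\delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBHM} P. Baldi, M. Berti, E. Haus, R. Montalto, \emph{Time quasi-periodic gravity water waves in finite depth}, Invent. Math. 214 (2018).

\bibitem{BBM} P. Baldi, M. Berti, R. Montalto, \emph{KAM for quasi-linear and fully nonlinear forced perturbations of Airy equation}, Math. Ann. 359 (2014).

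\bibitem{Bam} D. Bambusi, \emph{Reducibility of 1-d Schr\"odinger equation with time quasiperiodic unbounded perturbations, I}, arXiv:1606.04494.

\bibitem{BGMR} D. Bambusi, B. Gr\'ebert, A. Maspero, D. Robert, \emph{Growth of Sobolev norms for abstract linear Schr\"odinger equations}, J. Eur. Math. Soc. 23 (2021); arXiv:1706.09708.

\bibitem{Ber} M. V. Berry, \emph{Quantum phase corrections from adiabatic iteration}, Proc. Roy. Soc. London A 414 (1987).

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Sur le spectre des op\'erateurs elliptiques \`a bicaract\'eristiques toutes p\'eriodiques}, Comment. Math. Helv. 54 (1979).

\bibitem{CMC} P. J. D. Crowley, I. Martin, A. Chandran, \emph{Topological classification of quasiperiodically driven quantum systems}, Phys. Rev. B 99 (2019), 064306.

\bibitem{DLSV} P. Duclos, O. Lev, P. \v S\v tov\'\i\v cek, M. Vittot, \emph{Weakly regular Floquet Hamiltonians with pure point spectrum}, arXiv:math-ph/0103041.

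\bibitem{DS} P. Duclos, P. \v S\v tov\'\i\v cek, \emph{Floquet Hamiltonians with pure point spectrum}, Comm. Math. Phys. 177 (1996).

\bibitem{Eli} L. H. Eliasson, \emph{Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. 146 (1992).

\bibitem{EK} L. H. Eliasson, S. B. Kuksin, \emph{On reducibility of Schr\"odinger equations with quasiperiodic in time potentials}, Comm. Math. Phys. 286 (2009).

\bibitem{FMR} A. G. Fainshtein, N. L. Manakov, L. P. Rapoport, \emph{Some general properties of quasi-energetic spectra of quantum systems in classical monochromatic fields}, J. Phys. B 11 (1978).

\bibitem{FG} R. Feola, B. Gr\'ebert, \emph{Reducibility of Schr\"odinger equation on the sphere}, arXiv:1905.11964.

\bibitem{FGN} R. Feola, B. Gr\'ebert, T. Nguyen, \emph{Reducibility of Schr\"odinger equation on a Zoll manifold with unbounded potential}, J. Math. Phys. 61 (2020); arXiv:1910.10657.

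\bibitem{GP} B. Gr\'ebert, E. Paturel, \emph{On reducibility of quantum harmonic oscillator on $\R^d$ with quasiperiodic in time potential}, Ann. Fac. Sci. Toulouse Math. 28 (2019).

\bibitem{How} J. S. Howland, \emph{Floquet operators with singular spectrum, I, II}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 50 (1989), 309--323 and 325--334.

\bibitem{Kri} R. Krikorian, \emph{R\'eductibilit\'e presque partout des flots fibr\'es quasi-p\'eriodiques \`a valeurs dans des groupes compacts}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).

\bibitem{Kuk} S. B. Kuksin, \emph{Nearly integrable infinite-dimensional Hamiltonian systems}, Lecture Notes in Math. 1556, Springer, 1993.

\bibitem{MRH} I. Martin, G. Refael, B. Halperin, \emph{Topological frequency conversion in strongly driven quantum systems}, Phys. Rev. X 7 (2017); arXiv:1612.02143.

\bibitem{MR} A. Maspero, D. Robert, \emph{On time dependent Schr\"odinger equations: global well-posedness and growth of Sobolev norms}, J. Funct. Anal. 273 (2017); arXiv:1610.03359.

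\bibitem{Mon} R. Montalto, \emph{A reducibility result for a class of linear wave equations on $\T^d$}, arXiv:1702.06880.

\bibitem{Tay} M. E. Taylor, \emph{Pseudodifferential operators}, Princeton University Press, 1981.

\bibitem{Weg} F. Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B 44 (1981).

\bibitem{Wei} A. Weinstein, \emph{Asymptotics of eigenvalue clusters for the Laplacian plus a potential}, Duke Math. J. 44 (1977).

\end{thebibliography}

\end{document}
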